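\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newtheorem{prob}[theo]{Problem}
\newcommand{\RR}{\mathbb R}
\newcommand{\Na}{\nabla}
\newcommand{\ee}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\Si}{\Sigma}
\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title{On the multiplicity-one problem at infinite time for mean curvature flow in closed three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a mean curvature flow of embedded surfaces of bounded genus in a closed Riemannian three-manifold can converge with higher multiplicity, as $t\to\infty$, only to stable minimal surfaces. The flow may pass through a singular set of zero two-dimensional parabolic measure, and no curvature bound or genericity is assumed. We also show that the stable part of the limit is independent of the sequence of times, and that the whole limit is unique if the metric is real analytic. In particular, if the Ricci curvature is positive, the flow either disappears in finite time, or becomes smooth and subconverges smoothly with multiplicity one.
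\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the long-time behavior of surfaces $M_t$ which move in a closed Riemannian three-manifold $(N,g)$ by
\begin{equation}\label{eq:MCF}
\frac{\p \mathbf x}{\p t}=H\nu .
\end{equation}
Here $\nu$ is a local unit normal, $A(X,Y)=\langle\bar\Na_XY,\nu\rangle$ and $H=\tr A$. Li-Wang \cite{LW} ruled out higher multiplicity at a finite time singularity in $\RR^3$ with type-$I$ mean curvature. Their idea is that the gap between the sheets, normalized at carefully selected times, forces the limit to be stable. We use this idea to study the limit at infinite time in a closed manifold, where higher multiplicity does occur.

\subsection{Long-time limits of mean curvature flow}

Since (\ref{eq:MCF}) is the gradient flow of area, a solution which never disappears should approach a minimal surface. For embedded curves in a closed surface, Grayson \cite{Gr} proved that the flow shrinks to a point or subconverges to a closed geodesic. For mean convex hypersurfaces, White \cite{Wh00} proved that the flow disappears or converges to a stable minimal hypersurface, with multiplicity at most two.

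For general surfaces, most of the progress concerns finite times. Ilmanen \cite{Il95} showed that the tangent flows of an embedded flow in $\RR^3$ have smooth support, and conjectured that they have multiplicity one. After the work \cite{LW}, Bamler-Kleiner \cite{BK} proved this conjecture in full and developed a theory of almost regular flows through singularities. See \cite{Alt} for another proof at the first singular time, and Han-Wang \cite{HW} for higher dimensions under a bound on the total curvature.

At infinite time, Mramor-Sun \cite{MS} showed that the limits of almost regular flows in closed three-manifolds are smooth embedded minimal surfaces, possibly with multiplicity. The multiplicity cannot be removed in general: Chen-Sun \cite{CS} constructed smooth connected embedded flows in closed manifolds which converge with multiplicity two.

\subsection{The multiplicity-one problem and the main theorems}

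These results leave the following questions. To our knowledge they have been open even for smooth flows in the round three-sphere.

\begin{prob}\label{prob}
Does every unstable component of a long-time limit have multiplicity one? If the metric is real analytic, is the limit unique, whatever its multiplicities?
\end{prob}

We answer both questions affirmatively, for the following class of flows. A point in the space-time support of a Brakke flow is called regular if, in a space-time neighborhood, the flow is a smooth embedded solution of (\ref{eq:MCF}) with multiplicity one. The other points with $t>0$ form the singular set $\mathcal S$. We write $M_t$ for the time slices of the support.

\begin{defi}\label{defi:tame}
An integral Brakke flow $\{\mu_t\}_{t\ge0}$ of surfaces of finite area in $N$ is called tame if
\begin{enumerate}
\item[(1).] the two-dimensional parabolic Hausdorff measure of $\mathcal S$ is zero;
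\item[(2).] there is a constant $\gamma$ such that $b_1(M_t;\mathbb Z_2)\le\gamma$ for almost every $t$.
\end{enumerate}
\end{defi}

Every smooth closed embedded flow is tame. By White's stratification \cite{Wh97}, condition (1) holds for any unit-regular flow whose tangent flows are smooth self-shrinkers of multiplicity one. According to \cite{BK} this covers the almost regular flows, and in particular the innermost and outermost flows of a closed embedded surface, whose genus does not increase (cf. \cite{Wh95}). The paper \cite{BK} is written for $\RR^3$, and we refer to \cite{MS} for closed manifolds. These facts only supply examples and are not used in our proofs. We keep (2) as a hypothesis because other weak continuations can gain genus \cite{Ch}.

For a closed connected embedded minimal surface $\Si$, let
$$L=\Delta_\Si+V,\qquad V=|A_\Si|^2+\Ric(\nu,\nu).$$
We call $\Si$ \emph{$L$-stable} if $-\int_\Si\varphi L\varphi\ge0$ for all smooth functions $\varphi$. For a two-sided surface this is the usual stability. For a one-sided surface it is the stability of the two-sided double cover. Our main result is the following.

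\begin{theo}\label{theo:main}
Let $\mu_t$ be a tame flow in a closed Riemannian three-manifold. For large $t$ we can write $\mu_t=\mu_t'+\mu_t''$, where $\mu_t'$ and $\mu_t''$ are flows with disjoint, possibly empty, supports and the following properties.
\begin{enumerate}
\item[(1).] As $t\to\infty$, $\mu'_t$ converges to a finite sum of $L$-stable minimal surfaces with integer multiplicities.
\item[(2).] The flow $\mu_t''$ is smooth. Every sequence $t_j\to\infty$ has a subsequence along which $\mu''_t$ converges smoothly, with multiplicity one, to a closed embedded minimal surface with no $L$-stable component.
\end{enumerate}
In particular, in any subsequential limit of $\mu_t$, every component of multiplicity at least two is $L$-stable.
\end{theo}

The exception for stable surfaces is necessary. Besides the connected examples of \cite{CS}, any $m$ disjoint small graphs over a strictly stable two-sided minimal surface flow to it with multiplicity $m$.

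Simon's theorem \cite{Si83} on the uniqueness of limits requires smooth convergence. Theorem \ref{theo:main} allows us to drop this requirement.

\begin{theo}\label{theo:unique}
If $(N,g)$ is real analytic, then every tame flow has a unique limit as $t\to\infty$.
\end{theo}

For metrics which are only smooth, we do not claim that the limit of $\mu_t''$ is unique.

\begin{cor}\label{cor:Ric}
Suppose that $\Ric>0$, and let $\mu_t$ be a tame flow which does not disappear in finite time. Then $M_t$ is smooth and connected for large $t$, and all its subsequential limits are attained smoothly with multiplicity one. In the round sphere $S^3$ the flow converges, and if its genus is at most one, the limit is a great sphere or a Clifford torus.
\end{cor}

\subsection{Outline of the proof}

We follow the scheme of Li-Wang \cite{LW}: prove weak compactness, obtain stability along one special sequence of times from the logarithm of the gap, and then pass to all sequences. In \cite{LW} the bound on $H$ confines the necks between the sheets to Lipschitz curves in space-time. We have no such bound, so the necks may move fast, and a priori the convergence need not be smooth on any open set of space-time.\\

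\emph{Step 1. Separate the stable components.} We show that a piece of the flow which comes close to an $L$-stable surface at a late time converges to it. This uses barriers, together with the fact that a degenerate stable surface cannot be approximated by minimal surfaces which cross it. It remains to treat flows whose limits have no $L$-stable component.\\

\emph{Step 2. Find an equation for the gap.} We replace the height difference of \cite{LW} by
$$w=\frac1{k_++k_-},$$
where $k_\pm$ are the curvatures of the largest balls touching $M_t$ from its two sides. The functions $k_\pm$ come from the noncollapsing theory of Andrews \cite{An} and Andrews-Langford-McCoy \cite{ALM}, and Brendle \cite{Br15,Br16} found a favorable gradient term in their evolution. The gradient terms of the two sides add up exactly, so that in $\RR^3$ one has $(\p_t-\Delta)w\ge-|A|^2w$ everywhere. This inequality carries us across the singular set.

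However, its potential has the wrong sign, and each neck contributes an error of definite size. We remove both defects at times when little area is being lost. Where the sheets are almost parallel, we recover the full potential $V$ by changing the coupling in the two-point calculation with the tensor $A-Hg$, whose divergence is bounded. The remaining points lie in boundedly many almost static necks, which we remove by logarithmic cutoff functions. The idea of integrating the logarithm of a globally defined separation function, and of controlling it on the necks through the smallness of $H$, is due to Bamler-Kleiner \cite{BK}.\\

\emph{Step 3. Select the times.} We measure the overall size of the gap by a number $\delta(t)$. If $\delta$ is not bounded away from zero, we select times at which it is almost as small as it has ever been. The limit at these times is unstable, so Step 2 shows that $\delta$ has just been growing exponentially. This is a contradiction. Hence $\delta$ is bounded below, and every limit has multiplicity one.

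\subsection{Relation with min-max theory}

Theorem \ref{theo:main} is a parabolic counterpart of the multiplicity one conjecture of Marques and Neves, proved by Chodosh-Mantoulidis \cite{CM} for the Allen-Cahn construction in dimension three and by Zhou \cite{Zh} for the Almgren-Pitts construction. The closest statement is the theorem of Wang-Zhou \cite{WZ} that the unstable two-sided components in the Simon-Smith construction can be taken with multiplicity one. Those results concern limits of suitably chosen sequences. Theorem \ref{theo:main} applies to each individual flow line, with no perturbation of the metric or of the initial surface.

\subsection{List of notations}
\begin{itemize}
\item $\Na,\Delta$: operators on $M_t$. On $M_t$, $\p_t$ is taken along normal trajectories.
\item $\fa(t)$, $D(t)$: the area, and the maximal rate of area loss. See Section 2.
\item $k_\pm$, $k$, $w$, $f$, $G$: the auxiliary functions of Definition \ref{defi:w}.
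\item $\ell$, $v$, $\zeta$, $I(t)$, $J(t)$: the quantities in (\ref{eq:v}) and (\ref{eq:I}).
\item $\delta(t)$: the size of the gap, given by (\ref{eq:delta}).
\end{itemize}

\subsection{The organization}

Section 2 contains the compactness results. In Section 3 we carry out Steps 1 and 3, assuming two estimates for $w$. These estimates are proved in Section 4, and the main theorems in Section 5. The two-point calculation is given in the appendix.

\section{Weak compactness at large times}

\subsection{Some known results}

Let $\mu_t$ be a tame flow. A time $t>0$ is called regular if $M_t$ contains no singular point. By Definition \ref{defi:tame}, the regular times form an open set of full measure. The area $\fa(t)=\mu_t(N)$ is nonincreasing, and $\int_{t_1}^{t_2}\!\int H^2\le\fa(t_1)-\fa(t_2)$. At regular times the Gauss equation and the Gauss-Bonnet formula give
\begin{equation}\label{eq:GB}
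\int_{M_t}|A|^2\le\int_{M_t}H^2+C.
\end{equation}
We only consider times $t\ge2$, and we use the following standard facts.
\begin{enumerate}
\item[(F1)] (Monotonicity, \cite{Hu90,Il94,Wh97}.) We have $\mu_t(B_r(x))\le Cr^2$. When integral Brakke flows converge, the limit points of their space-time supports lie in the support of the limit.
\item[(F2)] (Local regularity, \cite{Bra,KT,To}.) If Brakke flows with unit density almost everywhere converge, on an open set of space-time, to a smooth static surface of multiplicity one, then the convergence is smooth on compact subsets.
\item[(F3)] (Avoidance, \cite{Il93,HeW}.) If $M_{t_0}$ is a disjoint union of two compact sets, then for $t\ge t_0$ the flow is a sum of two flows with disjoint supports. We call them pieces; they are again tame. A flow cannot make a first contact with a closed minimal surface. It also cannot make a first contact with a closed surface with $H\neq0$ from the side into which the mean curvature vector points.
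\item[(F4)] (Michael-Simon \cite{MiS}.) On a closed surface in $N$ we have $\|u\|_{L^2}\le C\int(|\Na u|+(1+|H|)|u|)$. So there is $\ee_0>0$ such that, at regular times with $\int H^2\le\ee_0$,
\begin{equation}\label{eq:Sob}
\|u\|_{L^2(M_t)}\le C\big(\|\Na u\|_{L^2(M_t)}+\|u\|_{L^1(M_t)}\big).
\end{equation}
\end{enumerate}

The next result is due to Ilmanen. It rests on Simon's decomposition into discs \cite{Si93}, Allard's theorem, the maximum principle and the removal of finitely many points.

\begin{lem}\label{lem:Il}(cf. \cite{Il95}, and \cite{MS} for three-manifolds)
Let $M_j$ be smooth properly embedded surfaces in a three-manifold with smoothly converging metrics. Assume that their area ratios and $\int|A|^2$ are locally uniformly bounded, and that $\int H^2\to0$. Then a subsequence converges as varifolds to a locally finite sum, with integer multiplicities, of disjoint smooth properly embedded minimal surfaces.
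\end{lem}

\subsection{Quiet sequences}

\begin{defi}
Let $D(t)=\sup_{0<h\le1}h^{-1}\big(\fa(t-h)-\fa(t+h)\big)$. A sequence of regular times $t_j\to\infty$ is called quiet if $D(t_j)\to0$.
\end{defi}

At a regular time we have $\int_{M_t}H^2=-\fa'(t)\le D(t)$. The weak type inequality for the maximal function gives
\begin{equation}\label{eq:max}
\big|\{t\in[t_1,t_2]: D(t)>\ee\}\big|\le C\ee^{-1}\big(\fa(t_1-1)-\fa(\infty)\big).
\end{equation}
Thus every sequence $t_j\to\infty$ lies within distance one of a quiet sequence.

\begin{prop}\label{prop:cpt}
\begin{enumerate}
\item[(1).] Let $t_j\to\infty$. Along a subsequence, and uniformly for bounded $t$, the measures $\mu_{t_j+t}$ converge to a finite sum $\sum m_i\Si_i$ of disjoint closed connected embedded minimal surfaces with integer multiplicities. The supports converge in Hausdorff distance. Along quiet sequences the convergence holds as varifolds.
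\item[(2).] Let $t_j$ be quiet, $x_j\in M_{t_j}$ and $r_j\to0$. Rescale the flow parabolically by $r_j^{-1}$ about $(x_j,t_j)$, in normal coordinates at $x_j$. A subsequence converges locally, in the same sense, to a static properly embedded minimal surface $\hat\Si\subset\RR^3$ through the origin, with integer multiplicities. Either $\hat\Si$ is a union of parallel planes, or it is connected and not flat.
\end{enumerate}
In both cases the flows converge smoothly near the components of multiplicity one.
\end{prop}

\begin{proof}
Let $0\le\chi\le1$ be a smooth function on $N$, let $t<t'$ and put $e=\fa(t)-\fa(t')$. Brakke's inequality for $\chi$ and for $1-\chi$ gives
$$|\mu_{t'}(\chi)-\mu_t(\chi)|\le e+e^{1/2}\Big(\int_t^{t'}\!\!\int|\bar\Na\chi|^2\Big)^{1/2}.$$
In case (1) the right-hand side tends to zero on intervals of bounded length. In case (2), take $\chi$ at scale $r_j$ and $t,t'=t_j+O(r_j^2)$. Then $e=o(r_j^2)$, and by (F1) the right-hand side is $o(r_j^2)$. So the limit is static in both cases.

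We identify the limit by applying Lemma \ref{lem:Il} along a quiet sequence, using (\ref{eq:GB}). The Hausdorff convergence and the smooth convergence follow from (F1) and (F2). The alternative in (2) is the strong halfspace theorem \cite{HM}.
\end{proof}

The proof of (1) applies equally to a sequence of pieces of the flow, since a piece loses no more area than the whole flow. If the limit in (1) is zero, then the flow disappears in finite time.

\section{The flow at infinite time}

\subsection{Convergence to $L$-stable components}

Let $\Si$ be $L$-stable and two-sided, and let $-L\varphi=\lambda_1\varphi$ with $\varphi>0$ and $\lambda_1\ge0$. We recall a standard foliation (cf. \cite{So}). The operator $L$ is invertible on the orthogonal complement of $\varphi$. By the implicit function theorem, there are normal graphs $\Si_s$ of functions $s\varphi+O(s^2)$ which foliate a neighborhood of $\Si$, and whose mean curvature vectors are
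\begin{equation}\label{eq:fol}
-c(s)\,\varphi\,\frac{\bar\Na s}{|\bar\Na s|},\qquad c(s)=\lambda_1s+O(s^2).
\end{equation}
If $\Si$ is one-sided, we work in the double cover of a tubular neighborhood. The foliation is invariant under the deck transformation, so $|s|$ is defined in $N$.

\begin{lem}\label{lem:thin}
Suppose that $\lambda_1=0$. For every $\Lambda$ there is $\rho_0>0$ with the following property. If $0<\rho<\rho_0$, there is no closed minimal surface $\Si'\subset\{|s|\le\rho\}$ of area at most $\Lambda$ on which $|s|$ takes all values in $[0,\rho]$.
\end{lem}

\begin{proof}
Write the metric as $\beta^2ds^2+g_s$. The tensor $\mathcal L_{\p_s}g$ has no mixed terms. So its trace on $T\Si'$ differs from its trace on the leaf by $O(|\Na s|^2)$, where $\Na$ is taken on $\Si'$. By (\ref{eq:fol}),
$$\dv_{\Si'}(s\,\p_s)=\beta^2|\Na s|^2+O\big(|s|^3+|s||\Na s|^2\big).$$
Since $\Si'$ is minimal, we get $\int_{\Si'}|\Na s|^2\le C\rho^3$ for small $\rho$.

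Divide $[0,\rho]$ into $K$ equal intervals. For one of them, the part of $\Si'$ on which $|s|$ lies in its interior has area at most $\Lambda/K$. Let $h$ be the tent function of $|s|$ on this interval, with maximum $1$. We fix $K$ so large that (F4) gives $\|h^n\|_{L^2}\le C\|\Na h^n\|_{L^1}$ for $n=1,2,3$. Then $\|h^n\|_{L^2}\le C\|h^{n-1}\|_{L^2}\|\Na h\|_{L^2}$, and so
$$\int_{\Si'}h^6\le C\Big(\int_{\Si'}|\Na h|^2\Big)^3\le C\rho^3.$$
On the other hand, $h=1$ at some point of $\Si'$, and $h\ge\frac12$ on a ball of radius $c\rho$ about this point. The monotonicity formula gives $\int h^6\ge c\rho^2$. This is impossible for small $\rho$.
\end{proof}

\begin{prop}\label{prop:stable}
Suppose that a subsequential limit of a tame flow has an $L$-stable component $\Si$. Then some piece of the flow converges to a positive integer multiple of $\Si$ as $t\to\infty$.
\end{prop}

\begin{proof}
Let $t_j$ be the sequence of times. Fix a neighborhood $U=\{|s|<s_0\}$ whose closure meets no other component of the limit, and let $\mu^j_t$, $t\ge t_j$, be the piece which starts from $M_{t_j}\cap U$. We claim that for each small $\rho>0$ and all large $j$, this piece stays in $\{|s|<\rho\}$ forever.

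Suppose not. Along a subsequence, let $t_j'$ be the first exit time. By Proposition \ref{prop:cpt} we have $t_j'-t_j\to\infty$. We may assume that the exit occurs on $\Si_\rho$. By (F3), a leaf with $c(s)\ge0$ cannot be reached from below. Since $M_{t_j}\cap U\to\Si$, it follows that $c<0$ on $(0,\rho]$. In particular $\lambda_1=0$.

A subsequence of $\mu^j_{t_j'}$ converges to a minimal surface in $\{|s|\le\rho\}$, and this surface has a component $\Si'$ which meets $\Si_\rho$. As $c<0$ on $(0,\rho]$, the maximum principle shows that $\min_{\Si'}s\le0$. This contradicts Lemma \ref{lem:thin}, and proves the claim.

Now fix $j$ so large that $\mu^j$ stays in $U$ and loses less than half of its area. For $i>j$ and $t\geq t_i$, the piece $\mu^j$ is contained in $\mu^i$. By the claim, its support is eventually contained in any neighborhood of $\Si$. Hence each of its limits is an integer multiple of $\Si$, and the integer is determined by its limiting area.
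\end{proof}

\subsection{The auxiliary functions}

Fix a small $\iota\in(0,1)$, less than the injectivity radius of $N$, and put $k_0=4/\iota$.

\begin{defi}\label{defi:w}
Let $t$ be a regular time. For $x,y\in M_t$ with $0<\dist(x,y)\le\iota$, set
$$z=\exp_x^{-1}y,\qquad d=|z|,\qquad\omega=\frac zd,\qquad q(x,y,t)=\frac{2\langle z,\nu(x)\rangle}{d^2},$$
where $\exp$ is the exponential map of $N$. We define
\begin{gather*}
k_\pm(x,t)=\max\Big\{k_0,\ \sup_y\,\pm q(x,y,t)\Big\},\qquad k=k_++k_-,\\
w=\frac1k,\qquad f=\log w,\qquad G=w\big(|\Na k_+|+|\Na k_-|\big).
\end{gather*}
\end{defi}

Changing the sign of $\nu$ exchanges $k_+$ and $k_-$, so the functions $k,w,f,G$ are globally defined. Note that $|q|\le2/d$. Hence only points with $d<\iota/2$ matter in the supremum.

In polar coordinates about the diagonal, $q$ extends smoothly to the diagonal, with values $A(e,e)$ for unit vectors $e$. Therefore $-k_-g\le A\le k_+g$. Moreover, near a regular time, $k_\pm$ is locally the supremum of a family of functions of $(x,t)$ with uniform $C^2$ bounds, so it is Lipschitz and semiconvex. We call a regular time $t$ \emph{typical} if $k_+$ and $k_-$ have second order Taylor expansions in space-time at almost every point of $M_t$. By Alexandrov's theorem, almost every time is typical.

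\begin{lem}\label{lem:scale}
Let $t_j$ be quiet, $x_j\in M_{t_j}$ and $r_j=w(x_j,t_j)$.
\begin{enumerate}
\item[(1).] If $\mu_{t_j}$ converges and $x_j$ tends to a point of multiplicity at least two, then $r_j\to0$.
\item[(2).] If $r_j\to0$, then in any limit at scale $r_j$ about $x_j$, the component through the origin has multiplicity one.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\rho_j>0$ be the infimum of the radii $\rho$ with $\mu_{t_j}(B_\rho(x_j))\ge\frac32\pi\rho^2$. If either statement fails, then $\rho_j/r_j\to0$ along a subsequence. In normal coordinates at $x_j$, the surface satisfies $|\langle z,\nu(x_j)\rangle|\le|z|^2/(2r_j)$. So any limit at scale $\rho_j$ is supported in a plane, and by Proposition \ref{prop:cpt} it is an integer multiple of this plane. But its area in the unit ball is $\frac32\pi$, a contradiction.
\end{proof}

Let $\Phi(s)=\log(1+e^s)$, so that $0<\Phi''<\Phi'<1$. Given a smooth function $\varphi:N\to(0,1]$ and constants $\sigma\ge0$ and $b\in\RR$, we put
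\begin{equation}\label{eq:v}
\ell=\log\varphi+\sigma t+b,\qquad v=\Phi(\ell-f)=\log(1+e^\ell k),\qquad\zeta=\varphi^2\Phi'(\ell-f).
\end{equation}
Let $U\subset N$ be an open set whose boundary does not meet the flow at the times under consideration. We define
\begin{equation}\label{eq:I}
I(t)=\int_{M_t\cap U}\varphi^2v,\qquad J(t)=\int_{M_t\cap U}\zeta G^2 .
\end{equation}
The following two estimates will be proved in Section 4.

\begin{theo}\label{theo:rough}
There is a constant $C$, depending on the flow, $\varphi$ and $\sigma$, but not on $b$ or $U$, such that at typical times
\begin{equation}\label{eq:rough}
I'+\frac1{16}J\le C\Big(1+I+\int_{M_t}H^2\Big).
\end{equation}
For any regular times $t_1<t_2$, the function $I$ is bounded on the regular times between them, and $I(t_2)-I(t_1)\le\int_{t_1}^{t_2}I'\,dt$. Consequently,
\begin{equation}\label{eq:Gron}
I(t_2)+\frac1{16}\int_{t_1}^{t_2}J\,dt\le e^{C(t_2-t_1)}\Big(I(t_1)+C(t_2-t_1)+C\big(\fa(t_1)-\fa(t_2)\big)\Big).
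\end{equation}
\end{theo}

\begin{theo}\label{theo:sharp}
Let $t_j$ be a quiet sequence of typical times such that $\mu_{t_j}$ converges. Let $\Si$ be the union of the components of the limit of multiplicity at least two, and let $U$ be a neighborhood of $\Si$ whose closure meets no other component. Assume that $L\varphi\ge\sigma\varphi$ on $\Si$. Define $I_j$ and $J_j$ with any constants $b=b_j$ for which $I_j(t_j)$ is bounded. Then
$$\limsup_{j\to\infty}\frac{I_j'(t_j)}{1+J_j(t_j)}\le0.$$
\end{theo}

\subsection{The size of the gap}

Assume that the flow does not disappear. For a regular time $t$, we define $\delta(t)>0$ by
\begin{equation}\label{eq:delta}
\int_{M_t}\log\big(1+\delta(t)k\big)=1.
\end{equation}
The next lemma shows that the value of the constant on the right-hand side matters little.

\begin{lem}\label{lem:delta}
There is a time $T_0$ such that for every $\Lambda>0$ there exists $c(\Lambda)>0$ with the following property. If $t_1\ge T_0$ and $t_2\in[t_1+1,t_1+3]$ are regular times, and $\delta_*>0$ satisfies $\int_{M_{t_1}}\log(1+\delta_*k)\le\Lambda$, then $\delta(t_2)\ge c(\Lambda)\delta_*$.
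\end{lem}

\begin{proof}
We use Theorem \ref{theo:rough} with $\varphi=1$, $\sigma=0$ and $U=N$. Choose $\tau\in(0,1)$, and then $T_0$, such that $e_0=\fa(T_0)-\fa(\infty)$ satisfies
$$e^{C\tau}\Big(\frac14+C\tau+Ce_0\Big)\le1,\qquad e_0\le\frac12\tau\ee_0.$$
Let $v=\log(1+\delta_*k)$. Since $|\Na v|^2\le\zeta G^2$, the inequality (\ref{eq:Gron}) bounds $\sup_t\int v$ and $\int\!\!\int|\Na v|^2$ on $[t_1,t_2]$ in terms of $\Lambda$. We have $\int H^2\le\ee_0$ on at least half of the interval $[t_2-\tau,t_2]$. By (\ref{eq:Sob}), this interval contains a regular time $t$ with $\int_{M_t}v^2\le C(\Lambda)$.

For $c\in(0,1)$ and $K>0$ we have $\log(1+c\delta_*k)\le ce^K+v^2/K$. Choosing first $K$ and then $c$, we obtain $\int_{M_t}\log(1+c\delta_*k)\le\frac14$. A second application of (\ref{eq:Gron}) gives $\int_{M_{t_2}}\log(1+c\delta_*k)\le1$.
\end{proof}

\subsection{The selection of times}

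\begin{theo}\label{theo:unstable}
Let $\mu_t$ be a tame flow such that no subsequential limit has an $L$-stable component. Then every subsequential limit has multiplicity one.
\end{theo}

\begin{proof}
Suppose that some limit has a component of higher multiplicity.

\emph{Step 1. The special sequence.} The given limit is also attained along a quiet sequence. By Lemma \ref{lem:scale}, along this sequence $k\to\infty$ uniformly near the component. Hence $\liminf_{t\to\infty}\delta(t)=0$. By Lemma \ref{lem:delta}, $\delta$ is bounded away from zero on bounded subintervals of $[T_0+2,\infty)$. So we can choose regular times $t_j\to\infty$ such that
\begin{equation}\label{eq:select}
\delta_j:=\delta(t_j)\to0,\qquad\delta(t)\ge\tfrac12\delta_j\quad\text{for all regular }t\in[T_0+2,t_j].
\end{equation}
Pass to a subsequence along which $\mu_{t_j}$ converges, and let $\Si$ and $U$ be as in Theorem \ref{theo:sharp}. They may be empty. No component of $\Si$ is $L$-stable. By extending first eigenfunctions, we find a smooth $\varphi:N\to(0,1]$ and $\sigma>0$ such that $L\varphi\ge\sigma\varphi$ on $\Si$.

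Fix $T>2$, and define $I_j$ and $J_j$ by using
$$\ell_j=\log\varphi+\sigma(t-t_j+T)+\log\frac{\delta_j}2.$$
Choose regular times $t_j^-\in[t_j-T-1,t_j-T]$ and $t_j^+\in[t_j-2,t_j-1]$. By (\ref{eq:select}) we have $I_j(t_j^-)\le1$.

\emph{Step 2. We show that $\limsup_jI_j(t_j^+)\le1$.} By (\ref{eq:Gron}), both $\sup I_j$ and $\int J_j\,dt$ are bounded on $[t_j^-,t_j^+]$, independently of $j$. By (\ref{eq:max}) there are $\ee_j\to0$ such that the sets $E_j=\{t\in[t_j^-,t_j^+]:D(t)>\ee_j\}$ satisfy $|E_j|\to0$. The inequality (\ref{eq:rough}) gives
$$\int_{E_j}I_j'\,dt\le C(T)|E_j|+C\big(\fa(t_j^-)-\fa(\infty)\big)\to0.$$
Any sequence of typical times chosen from $[t_j^-,t_j^+]\setminus E_j$ is quiet, and it has the same limit as $t_j$. Hence Theorem \ref{theo:sharp} gives $I_j'\le o(1)(1+J_j)$, uniformly at such times. We integrate and apply Theorem \ref{theo:rough}.

\emph{Step 3. The contradiction.} Outside $U$ the convergence is smooth with multiplicity one, so $k$ is bounded there. Put $\varphi_0=\min\varphi$ and $\delta_j^*=\frac12\varphi_0e^{\sigma(T-2)}\delta_j$. Since $\delta_j^*\to0$, Step 2 implies that for large $j$
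$$\int_{M_{t_j^+}}\log(1+\delta_j^*k)\le2\varphi_0^{-2}.$$
Lemma \ref{lem:delta} gives $\delta_j\ge c(2\varphi_0^{-2})\,\delta_j^*$. As $\varphi_0$ and $\sigma$ do not depend on $T$, this is false when $T$ is large.
\end{proof}

\section{Estimates of the auxiliary functions}

In this section we prove Theorems \ref{theo:rough} and \ref{theo:sharp}. Spatial integrals are taken over $M_t\cap U$. At a typical time,
\begin{equation}\label{eq:Iprime}
I'=\int\zeta\big(\sigma+H\p_\nu\ell-\p_tf\big)+\int v\big(2\varphi H\p_\nu\varphi-\varphi^2H^2\big).
\end{equation}
We also note that
\begin{equation}\label{eq:zeta}
\Na\zeta=2\zeta\Na\ell+\varphi^2\Phi''\,\Na(\ell-f),\qquad|\Na f|\le G,\qquad|\Na\zeta|\le C\zeta(1+G).
\end{equation}

\subsection{The differential inequalities}

Put $B_\pm=k_\pm g\mp A\ge0$ and $S=A-Hg$. By the Codazzi equation, $|\dv S|\le C$. We write $\omega^\top$ for the projection of $\omega$ to $T_xM_t$. The next proposition is proved in the appendix, and its constants depend only on $N$. Reversing $\nu$ gives the corresponding statements for $k_-$.

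\begin{prop}\label{prop:two}
Let $t$ be regular, and suppose that $k_+$ has a second order Taylor expansion at $(x,t)$. There is a vector $\Ga_+\in T_xM_t$ with $|\Na k_+-B_+\Ga_+|\le C$ such that the following hold at $(x,t)$.
\begin{enumerate}
\item[(1).] $(\p_t-\Delta)k_+\le|A|^2k_+-2B_+(\Ga_+,\Ga_+)+C(k_++|A|)$.
\item[(2).] If $k_0<k_+=q(x,y,t)$ for some $y\ne x$, then
$$\p_tk_+\le C\big(d^{-3}+|H|d^{-2}+|\Na H|d^{-1}\big).$$
\item[(3).] If in addition $|\omega^\top|+k_+^{-1}(1+|A|)+k_+^{-2}|\Na A|\le\ee$ with $\ee$ sufficiently small, then for every $\theta\in[0,1]$,
\begin{align*}
\p_tk_+\le{}&\Big\langle g+\frac{4\theta}{k_+}S,\Na^2k_+\Big\rangle-2B_+(\Ga_+,\Ga_+)+C\ee k_+\big(1+|A|^2+|\Na\log k_+|^2\big)\\
&+k_+\Big((1-4\theta+2\theta^2)|A|^2-\Ric(\nu,\nu)+4H^2\Big).
\end{align*}
\end{enumerate}
\end{prop}

Let $\mathcal G=w\sum_\pm B_\pm(\Ga_\pm,\Ga_\pm)$. The tensors $B_\pm$ are simultaneously diagonal, and $B_++B_-=kg$. The Cauchy-Schwarz inequality in each principal direction therefore gives $w|B_+\Ga_++B_-\Ga_-|\le\sqrt{\mathcal G}$. It follows that
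\begin{equation}\label{eq:G}
|\Na f|\le\sqrt{\mathcal G}+Cw,\qquad\mathcal G\ge|\Na f|^2-Cw|\Na f|,\qquad G\le\sqrt{2\mathcal G}+Cw.
\end{equation}

\begin{lem}\label{lem:super}
Let $\tau>0$ and $f_\tau=\log(w+\tau)$. At typical times we have, in the weak sense on $M_t$ and with $C$ independent of $\tau$,
\begin{align}
(\p_t-\Delta)f&\ge\tfrac18G^2-|A|^2-C,\label{eq:f}\\
(\p_t-\Delta)f_\tau&\ge\tfrac12|\Na f_\tau|^2-|A|^2-C.\label{eq:ftau}
\end{align}
\end{lem}

\begin{proof}
We add part (1) of Proposition \ref{prop:two} for the two signs, and use $w|A|\le2$. Almost everywhere,
$$(\p_t-\Delta)f\ge2\mathcal G-|\Na f|^2-|A|^2-C.$$
Since $w$ is bounded, (\ref{eq:G}) now gives (\ref{eq:f}). It also gives
$$(\p_t-\Delta)w\ge-(|A|^2+C)w-C|\Na w|,$$
which implies (\ref{eq:ftau}). The functions $f$ and $f_\tau$ are semiconcave, so the singular parts of their Laplacians are nonpositive. Hence the inequalities hold weakly.
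\end{proof}

\subsection{Estimates across the singular set}

The value of $k$ at a regular point depends on other parts of the flow, which may be singular. The next lemma deals with this dependence.

\begin{lem}\label{lem:Lip}
Every regular point has a neighborhood in which $k$ is bounded and, along normal trajectories, $k(x,t')\le k(x,t)+C(t'-t)$ for all regular times $t<t'$. The constant may depend on the neighborhood.
\end{lem}

\begin{proof}
If $h$ is a smooth function on $N\times[t,t']$ and $\Lambda=\sup(|\p_th|+2|\bar\Na^2h|)$, then
\begin{equation}\label{eq:mp}
\max_{M_{t'}}h\le\max_{M_t}h+\Lambda(t'-t).
\end{equation}
This follows from Brakke's inequality with the test function $(h(\cdot,s)-\max_{M_t}h-\Lambda(s-t))_+^4$.

Choose a small $d_0$ such that, for nearby times, the flow is smooth within distance $2d_0$ of the given point. The supremum of $\pm q$ over $d\le d_0$ is Lipschitz in time. For the remaining points $y$, apply (\ref{eq:mp}) to $h=\pm\beta(d)q$, regarded as a function of $y\in N$ and of time. Here $0\le\beta\le1$ is a cutoff function with $\beta=1$ on $[d_0,\iota/2]$ and support in $(d_0/2,\iota)$. The function $k_\pm$ is the maximum of $k_0$ and these two quantities.
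\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:rough}]
The second integral in (\ref{eq:Iprime}) is at most $\int v|\bar\Na\varphi|^2\le CI$. By (\ref{eq:f}),
$$-\int\zeta\,\p_tf\le\int\Na\zeta\cdot\Na f-\frac18J+\int(|A|^2+C).$$
By (\ref{eq:zeta}) we have $\Na\zeta\cdot\Na f\le C\zeta G\le\frac1{16}\zeta G^2+C$. Together with (\ref{eq:GB}), this proves (\ref{eq:rough}).

Now let $t_1<t_2$ be regular times. Given $\ee>0$, cover the compact set $\mathcal S\cap\{t_1\le t\le t_2\}$ by finitely many parabolic balls, centered in this set, with radii satisfying $\sum r_i^2<\ee$. Let $0\le\chi_i\le1$ vanish on the $i$-th ball, equal $1$ outside its double, and satisfy $|\bar\Na\chi_i|^2+|\p_t\chi_i|\le Cr_i^{-2}$. Put $\chi=\min_i\chi_i$. For small $\ee$ we have $\chi=1$ at times $t_1$ and $t_2$. By (F1),
\begin{equation}\label{eq:cap}
\int_{t_1}^{t_2}\!\!\int\sum_i\big(|\bar\Na\chi_i|^2+|\p_t\chi_i|\big)\le C\ee,
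\end{equation}
where the derivatives are taken in $N\times\RR$.

Let $v_\tau=\Phi(\ell-f_\tau)$ and $I_\tau=\int\varphi^2v_\tau$. The function $v_\tau$ is bounded, and it is increasing in $k$. By Lemma \ref{lem:Lip}, $\int\varphi^2\chi^2v_\tau$ becomes nonincreasing on the set of regular times after we subtract a linear function. So its increment is at most the integral of its derivative.

To estimate this derivative, we test (\ref{eq:ftau}) with $\zeta_\tau=\varphi^2\chi^2\Phi'(\ell-f_\tau)$. Since
$$\Na\zeta_\tau\cdot\Na f_\tau\le\tfrac12\zeta_\tau|\Na f_\tau|^2+2|\Na(\varphi\chi)|^2+C,$$
the calculation (\ref{eq:Iprime}) gives, for almost every $t$,
$$\frac d{dt}\int\varphi^2\chi^2v_\tau\le C\Big(1+I_\tau+\int_{M_t}H^2\Big)+C(1+\sup v_\tau)\int\sum_i\big(|\bar\Na\chi_i|^2+|\p_t\chi_i|\big).$$
We integrate and let $\ee\to0$. By (\ref{eq:cap}),
\begin{equation}\label{eq:Itau}
I_\tau(t_2)\le I_\tau(t_1)+C\int_{t_1}^{t_2}\Big(1+I_\tau+\int_{M_t}H^2\Big)dt.
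\end{equation}
Gronwall's inequality bounds $I_\tau$ independently of $\tau$. Letting $\tau\to0$, we see that $I$ is bounded and also satisfies (\ref{eq:Itau}). Thus, on the regular times, $I$ is the sum of an absolutely continuous function and a nonincreasing one. Hence $I(t_2)-I(t_1)\le\int I'\,dt$. Finally, (\ref{eq:Gron}) follows from (\ref{eq:rough}) and Gronwall's inequality.
\end{proof}

\subsection{Estimates near the necks}

From now on we assume the hypotheses of Theorem \ref{theo:sharp}, and write $M_j=M_{t_j}\cap U$. By Lemma \ref{lem:scale} and (\ref{eq:GB}),
\begin{equation}\label{eq:quiet}
\sup_{M_j}w\to0,\qquad\int_{M_j}H^2\to0,\qquad\int_{M_j}|A|^2\le C.
\end{equation}
Fix a small $\alpha>0$. The constants $C$ below do not depend on $\alpha$.

\begin{defi}
A point $x\in M_j$ is called $\alpha$-flat if
\begin{enumerate}
\item[(1).] $w(1+|A|)+w^2|\Na A|\le\alpha^5$ at $x$;
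\item[(2).] for each sign with $k_\pm\ge\alpha k$, every $y\ne x$ with $\pm q(x,y,t_j)=k_\pm$ satisfies $|\omega^\top|\le\alpha^5$.
\end{enumerate}
\end{defi}

\begin{lem}\label{lem:neck}
Suppose that the points $x_j\in M_j$ are not $\alpha$-flat. Then every limit at scale $w(x_j,t_j)$ about $x_j$ is connected, is not flat, and has multiplicity one.
\end{lem}

\begin{proof}
By Lemma \ref{lem:scale}, the component through the origin has multiplicity one. So by Proposition \ref{prop:cpt} we only need to exclude a union of parallel planes. In that case the convergence is smooth near the origin, and condition (1) holds for large $j$. Hence (2) fails along a subsequence, say for the sign $+$ and points $y_j$.

After rescaling, we may assume that $k_+(x_j)\to\kappa\in[\alpha,1]$ and $y_j\to y$. We have $y\ne0$, since $q(x_j,\cdot,t_j)\to0$ uniformly near the origin. The open ball $\{\kappa|z|^2<2\langle z,\nu\rangle\}$ is disjoint from the limit, and $y$ lies on its boundary. But $y$ also lies on one of the planes, which are orthogonal to $\nu$. So $y$ is the point of the sphere opposite to the origin. Thus $\omega^\top\to0$, a contradiction.
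\end{proof}

The covering argument in the next lemma is modelled on Ros \cite{Ro}.

\begin{lem}\label{lem:cutoff}
After passing to a subsequence, there are Lipschitz functions $\eta_j:M_j\to[0,1]$, vanishing at all points which are not $\alpha$-flat, such that
$$\int|\Na\eta_j|^2\le\alpha^2,\qquad\int_{\{\eta_j<1\}}\big(1+(\p_tf)_-\big)\to0.$$
\end{lem}

\begin{proof}
\emph{Step 1.} We construct finitely many sequences $x_j^1,\dots,x_j^n$ of points which are not $\alpha$-flat, each having a limit $\hat\Si^i$ at the scale $r^i_j=w(x_j^i,t_j)$. Suppose that some of them have been chosen. If there is a constant $K$ such that, for large $j$, all points outside $\bigcup_iB_{Kr_j^i}(x_j^i)$ are $\alpha$-flat, we stop.

Otherwise, along a subsequence we find points $x_j$ which are not $\alpha$-flat, have a limit at the scale $r_j=w(x_j,t_j)$, and satisfy $\dist(x_j,x_j^i)/r_j^i\to\infty$ for each $i$. We claim that $\dist(x_j,x_j^i)/r_j\to\infty$ as well. If not, then along a subsequence $r_j^i/r_j\to0$, while $x_j^i$ stays in a bounded region at scale $r_j$. By Lemma \ref{lem:neck} the convergence at scale $r_j$ is smooth, so $\hat\Si^i$ would be flat. This proves the claim, and we add $x_j$ to the list.

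The limits $\hat\Si^i$ thus arise from disjoint regions of $M_j$. A properly embedded minimal surface in $\RR^3$ which is not flat has $\int|A|^2\ge8\pi$. By (\ref{eq:quiet}), the process stops.

\emph{Step 2.} For $R>K$, let $\eta_j$ be the minimum over $i$ of the logarithmic cutoff functions which vanish on $B_{Kr_j^i}(x_j^i)$ and equal $1$ outside $B_{Rr_j^i}(x_j^i)$. If $n=0$, put $\eta_j=1$. By (F1), $\int|\Na\eta_j|^2\le Cn/\log(R/K)$ when $R\geq 2K$. We fix $R$ so that this is at most $\alpha^2$. The area of the $i$-th ball is at most $CR^2(r_j^i)^2$. So it remains to show that, after rescaling by $(r_j^i)^{-1}$, we have $\p_tf\ge-o(1)$ almost everywhere in $B_R$, uniformly.

The rescaled flows converge smoothly on compact sets to the static surface $\hat\Si^i$. Since $\hat\Si^i$ lies in none of its tangent planes, $k\ge c>0$ in $B_R$. Consider a point of $B_R$ at which $k_\pm$ is twice differentiable, and let $R'$ be large. There are three cases.
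\begin{itemize}
\item If $k_\pm$ equals the rescaled constant $k_0$, then $\p_tk_\pm=0$.
\item If the supremum is attained within distance $R'$, possibly on the diagonal, then $\p_tk_\pm=\pm\p_tq$. This tends to zero uniformly, by the smooth convergence.
\item Otherwise, part (2) of Proposition \ref{prop:two}, which is scale invariant, gives $\p_tk_\pm\le CR'^{-3}+o(1)$.
\end{itemize}
Since $\p_tf=-\p_tk/k$ and $R'$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Estimates away from the necks}

We extend the potential $V$ from $\Si$ to a continuous function on $N$.

\begin{lem}\label{lem:away}
With $\eta=\eta_j$, for large $j$ we have
$$\int\zeta\,\p_tf\ge\int\eta^2\big(\zeta|\Na f|^2-\Na\zeta\cdot\Na f+V\zeta\big)-C\alpha(1+J_j).$$
\end{lem}

\begin{proof}
\emph{Step 1. The pointwise inequality.} Choose a smooth function $\theta$ with values in $[0,1]$ such that $\theta=0$ on $[0,\alpha]$, $\theta=1$ on $[2\alpha,1]$ and $|\theta'|\le2/\alpha$. Put
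$$\theta_\pm=\theta(k_\pm/k),\qquad W_\pm=\pm\frac{4\theta_\pm}{k\,k_\pm}S.$$
Consider an $\alpha$-flat point at which $k_+$ and $k_-$ are twice differentiable. For a sign with $k_\pm<\alpha k$, we use part (1) of Proposition \ref{prop:two}. For a sign with $k_\pm\ge\alpha k$, we have $k_\pm>\max\{k_0,|A|\}$, so the supremum is attained off the diagonal. Then we use part (3) with $\theta=\theta_\pm$ and $\ee=2\alpha^3$.

The coefficient $1-4\theta_\pm+2\theta_\pm^2$ is at most $1$, and it equals $-1$ unless $k_\pm<2\alpha k$. Adding the two inequalities and using (\ref{eq:G}), we obtain
\begin{align}
\p_tf\ge{}&-\sum_\pm\langle wg+W_\pm,\Na^2k_\pm\rangle+2|\Na f|^2+|A|^2+\Ric(\nu,\nu)\nonumber\\
&-4H^2-C\alpha(1+|A|^2+G^2).\label{eq:point}
\end{align}

\emph{Step 2. Integration by parts.} The tensors $W_\pm$ are Lipschitz. Since $|\dv S|\le C$, at $\alpha$-flat points we have
$$|W_\pm|\le C\alpha^{-1}w^2|A|\le C\alpha w,\qquad|\dv W_\pm|\le C\alpha^{-2}w^2(1+|A|G)\le C\alpha w(1+G).$$
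In particular $wg+W_\pm>0$ wherever $\eta>0$. The singular parts of the Hessians of $k_\pm$ are nonnegative. So we may multiply (\ref{eq:point}) by $\xi=\eta^2\zeta$ and integrate by parts, on the two-sided double cover if necessary. This gives
\begin{align*}
-\sum_\pm\int\xi\langle wg+W_\pm,\Na^2k_\pm\rangle\ge{}&-\int\big(\Na\xi\cdot\Na f+\xi|\Na f|^2\big)\\
&-C\alpha\int G\big(|\Na\xi|+\xi(1+G)\big).
\end{align*}
By Lemma \ref{lem:cutoff} we have $\int\zeta G|\Na\eta|\le\alpha J_j^{1/2}$ and $\int(1-\eta^2)\zeta\,\p_tf\ge-o(1)$. Using also (\ref{eq:zeta}) and (\ref{eq:quiet}), we obtain the stated inequality with $|A|^2+\Ric(\nu,\nu)$ in place of $V$.

\emph{Step 3. The potential.} Let $\Pi=\nu\otimes\nu$ on $M_j$, and let $\Pi_0$ be a smooth tensor field on $N$ which extends the corresponding tensor of $\Si$. With covariant derivatives taken along $M_j$,
$$|A|^2=\tfrac12|\Na\Pi|^2\ge\tfrac12|\Na\Pi_0|^2+\langle\Na\Pi_0,\Na(\Pi-\Pi_0)\rangle.$$
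The function $\frac12|\Na\Pi_0|^2+\Ric(\nu,\nu)$ depends continuously on the point and the tangent plane, and it equals $V$ on $T\Si$. By the varifold convergence, its difference from $V$ tends to zero in $L^1(M_j)$. For the same reason, $\|\Pi-\Pi_0\|_{L^2(M_j)}\to0$. Since $|\Delta\Pi_0|\le C(1+|H|)$, we have
$$\Big|\int\xi\langle\Na\Pi_0,\Na(\Pi-\Pi_0)\rangle\Big|\le C\int|\Pi-\Pi_0|\big(1+|H|+|\Na\xi|\big)\le o(1)(1+J_j).$$
This proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{theo:sharp}}

Pass first to a subsequence which realizes the upper limit, and then to the subsequence given by Lemma \ref{lem:cutoff}. By (\ref{eq:zeta}), we have the identity
$$\zeta|\Na f|^2-\Na\zeta\cdot\Na f=\zeta|\Na\ell|^2-\Na\zeta\cdot\Na\ell+(\zeta+\varphi^2\Phi'')|\Na(f-\ell)|^2.$$
We insert this in Lemma \ref{lem:away}, drop the last term and integrate by parts. Since $\Delta\ell+|\Na\ell|^2=\Delta\varphi/\varphi$, we get
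$$\int\zeta\,\p_tf\ge\int\eta^2\zeta\Big(\frac{\Delta\varphi}\varphi+V\Big)-C\alpha(1+J_j).$$
On $M_j$ we have $\Delta\varphi=\tr_{TM_j}\bar\Na^2\varphi+H\p_\nu\varphi$. The varifold convergence and the assumption $L\varphi\ge\sigma\varphi$ therefore show that the negative part of $\Delta\varphi/\varphi+V-\sigma$ tends to zero in $L^1(M_j)$. Moreover $\int(1-\eta^2)\to0$. Hence, for large $j$,
$$\int\zeta(\sigma-\p_tf)\le C\alpha(1+J_j).$$
The remaining terms in (\ref{eq:Iprime}) are at most $C\|H\|_{L^2}(1+\|v\|_{L^2})$. Since $I_j$ is bounded and $|\Na v|^2\le C\zeta(1+G^2)$, the inequality (\ref{eq:Sob}) shows that they are $o(1)(1+J_j)$. So the upper limit is at most $C\alpha$. As $\alpha$ is arbitrary, the theorem follows.\qed

\section{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{theo:main}]
If some subsequential limit has an $L$-stable component, we remove the piece given by Proposition \ref{prop:stable}, and repeat the argument for the remaining flow. The areas of closed minimal surfaces in $N$ have a positive lower bound, and each removal lowers the limiting area by at least this amount. So the process stops. Let $\mu'_t$ be the sum of the removed pieces. Then (1) holds.

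The remainder $\mu_t''$ is tame, and none of its limits has an $L$-stable component. By Theorem \ref{theo:unstable} and Proposition \ref{prop:cpt}, every sequence $t_j\to\infty$ has a subsequence along which $\mu''_{t_j+t}$ converges smoothly with multiplicity one. In particular, the singular times of $\mu_t''$ form a bounded set. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:unique}]
The flow $\mu_t'$ converges by Theorem \ref{theo:main}. For large $t$, $\mu_t''$ is a smooth flow of closed surfaces which converges smoothly to a minimal surface along some sequence of times. In a real analytic manifold such a flow converges as $t\to\infty$, by Simon's theorem \cite{Si83}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Ric}]
If $\Ric>0$, the test function $\varphi=1$ shows that no minimal surface is $L$-stable. Hence $\mu_t'=0$. Every limit is connected by Frankel's theorem \cite{Fr}, so $M_t$ is connected for large $t$. In $S^3$ the flow converges by Theorem \ref{theo:unique}, and the limit has the same genus as $M_t$ for large $t$. The last statement now follows from the classification of minimal spheres by Almgren \cite{Al} and of embedded minimal tori by Brendle \cite{Br13}.
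\end{proof}

\appendix
\section{The two-point calculation}

In this appendix we prove Proposition \ref{prop:two}. The calculation follows \cite{An,ALM,Br15,Br16}. We give the details because we need the exact curvature term, error terms which stay bounded near the diagonal, and a more general coupling of the two points.

Write $\psi=k_+$ and $B=B_+$. Let $e_1,e_2$ be principal directions at $x$, with principal curvatures $\lambda_1\ge\lambda_2$. If $\psi=k_0$ at $(x,t)$, then $\psi$ has a minimum there, and (1) holds with $\Ga_+=0$. So we assume that $\psi>k_0$.

\subsection{The diagonal case}

Suppose that the supremum is attained only on the diagonal, so that $\psi=\lambda_1$. Along the geodesic of $M_t$ which starts from $x$ with unit velocity $e$, we have
$$q=A(e,e)+\frac s3\Na_eA(e,e)+O(s^2),$$
where $s$ takes both signs. Hence $\Na_eA(e,e)=0$ whenever $A(e,e)=\lambda_1$. Since $\psi g\ge A$ nearby, we also have $\Na_i\psi=\Na_iA_{11}$. By \cite{Hu86}, the Weingarten map satisfies $(\p_t-\Delta)A=|A|^2A+O(1+|A|)$.

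If $\lambda_1>\lambda_2$, then $\lambda_1$ is smooth near $(x,t)$, and
$$(\p_t-\Delta)\psi\le(\p_t-\Delta)\lambda_1\le|A|^2\psi-\frac{2(\Na_1A_{12})^2}{\lambda_1-\lambda_2}+C(1+|A|).$$
We take $\Ga_+=(\lambda_1-\lambda_2)^{-1}\Na_1A_{12}\,e_2$. Since $\Na_1\psi=0$, the Codazzi equation gives $|\Na\psi-B\Ga_+|\le C$.

If $\lambda_1=\lambda_2$, then the symmetrization of $\Na A$ vanishes, so $|\Na\psi|\le|\Na A|\le C$ by the Codazzi equation. Comparing $\psi$ with $A(e,e)$, for a unit field $e$ obtained by parallel transport, gives (1) with $\Ga_+=0$.

\subsection{Derivatives of the distance}

Let $\Om=\frac12\dist^2$ on $N\times N$. Our convention is that $R(X,Y,X,Y)$ is the sectional curvature when $X,Y$ are orthonormal. We identify $T_yN$ with $T_xN$ by parallel transport. For $E=(X,Y)$, the first and second variation formulas give, at $(x,y)$,
\begin{align}
D\Om(E)&=\langle z,Y-X\rangle,\label{eq:A1}\\
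D^2\Om(E,E)&=|X-Y|^2-\tfrac13\big(R(X,z,X,z)+R(X,z,Y,z)+R(Y,z,Y,z)\big)+O(d^3).\label{eq:A2}
\end{align}
All third derivatives of $\Om$ are $O(d)$. We need one of them precisely:
\begin{equation}\label{eq:A3}
(D^2_{E,E}D\Om)(\nu,0)=R(X,\nu,X,z)-2cR(\nu,\omega,X,z)+O(d^2)\qquad\text{if }Y=X+c\omega.
\end{equation}

To see this, use normal coordinates at $x$. There $2\Om(p,p')=|p-p'|^2-\frac13R(p,p',p,p')$, up to a smooth remainder of order five. The geodesics with velocities $X$ and $Y$ are $p(s)=sX$ and a curve $p'(s)$ starting from $z$ with initial acceleration $-\frac23R(Y,z,Y,\cdot)+O(d^2)$. The parallel extension of $\nu$ along $p(s)$ is $\nu+\frac{s^2}6R(X,\nu,X,\cdot)+O(s^3)$. Differentiating $\langle p-p',\nu\rangle-\frac13R(\nu,p',p,p')$ twice in $s$ gives
$$\tfrac23R(Y,z,Y,\nu)-\tfrac13R(X,\nu,X,z)-\tfrac23\big(R(\nu,Y,X,z)+R(\nu,z,X,Y)\big)+O(d^2).$$
For $Y=X+c\omega$ this is (\ref{eq:A3}).

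\subsection{The off-diagonal case}

Suppose that $\psi=q(x,y,t)$ with $y\ne x$. Then the function
$$Z(x,y,t)=\psi(x,t)\,\Om(x,y)+D\Om(\nu(x,t),0)$$
is nonnegative nearby and vanishes at the given point. So its first derivatives vanish there, and its spatial Hessian is nonnegative. Write $z_\nu=\langle z,\nu\rangle$ and $\omega_i=\langle\omega,e_i\rangle$. We have
$$z_\nu=\psi\Om,\qquad\psi d=2\langle\omega,\nu\rangle\le2.$$
We set $\Ga=\Ga_+=z^\top/\Om$.\\

\emph{Step 1. The first derivatives.} Write the Hessian of $\Om$ in the first variable as $g+\beta$. Then $\beta=O(d^2)$ and $\beta(z,\cdot)=0$. The equation $\Na_xZ=0$ reads
\begin{equation}\label{eq:A4}
\Na\psi=B\Ga-\Om^{-1}\beta(\nu,\cdot)^\top=B\Ga+O(1).
\end{equation}
Moreover $\beta(\nu,z^\top)=-z_\nu\beta(\nu,\nu)$ and $\beta(\nu,\nu)=O(d^2|\omega^\top|^2)$. Hence
\begin{equation}\label{eq:A5}
\langle\Na\psi,\Ga\rangle=B(\Ga,\Ga)+O(\psi|\omega^\top|^2).
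\end{equation}
The ambient gradient of $Z$ in $y$ is $\psi z-\nu+O(d^2)$, and it is normal to $M_t$. The vector $\nu-\psi z$ is the reflection of $\nu$ in the plane $\omega^\perp$. Therefore $T_yM_t$ has an orthonormal basis
$$e_i'=e_i-2\omega_i\omega+O(d^2).$$

Let $\vec H'$ be the mean curvature vector at $y$. We have
\begin{align*}
0\le\Delta_yZ&=\langle\bar\Na_yZ,\vec H'\rangle+O(\psi+d),\\
0=\p_tZ&=\Om\,\p_t\psi+\langle\bar\Na_yZ,\vec H'\rangle+O(|H|+d|\Na H|).
\end{align*}
Since $\psi\le2/d$ and $d\le1$, these two relations prove (2).\\

\emph{Step 2. The second derivatives.} Let $E_i=(e_i,e_i')$, and let $Q=\sum_i\Na^2Z(E_i,E_i)\ge0$, with the Hessian taken on $M_t\times M_t$. In $\p_tZ-Q$, the terms which come from the velocities of $x$ and $y$ cancel those which come from the mean curvature vectors. Thus
\begin{align}
-Q={}&\Om(\p_t-\Delta)\psi-2\sum_i\Na_i\psi\,D\Om(E_i)-\psi\sum_iD^2\Om(E_i,E_i)\nonumber\\
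&+2\sum_i\lambda_iD^2\Om\big(E_i,(e_i,0)\big)-\sum_i(D^2_{E_i,E_i}D\Om)(\nu,0)-\langle z,(\p_t-\Delta)\nu\rangle.\label{eq:A6}
\end{align}
From $\p_t\nu=-\Na H$ and the Codazzi equation we get $(\p_t-\Delta)\nu=|A|^2\nu-\Ric(\nu,\cdot)^\top$.

Write $\approx$ for equality up to $O\big(d^2(\psi|\omega^\top|+|A|+1)\big)$. By (\ref{eq:A1})--(\ref{eq:A4}), the last five terms of (\ref{eq:A6}) are
\begin{align*}
-2\sum\Na_i\psi\,D\Om(E_i)&\approx4\langle\Na\psi,z\rangle,\\
-\psi\sum D^2\Om(E_i,E_i)&\approx-4\psi|\omega^\top|^2+\psi d^2\Ric(\nu,\nu),\\
2\sum\lambda_iD^2\Om\big(E_i,(e_i,0)\big)&\approx4A(\omega^\top,\omega^\top),\\
-\sum(D^2_{E_i,E_i}D\Om)(\nu,0)&\approx-\Ric(\nu,z)+4z_\nu R(\nu,\omega,\nu,\omega)\approx-\Ric(\nu,z),\\
-\langle z,(\p_t-\Delta)\nu\rangle&=-z_\nu|A|^2+\Ric(\nu,z^\top).
\end{align*}
The terms $\Ric(\nu,z^\top)$, which are only of order $d$, cancel. Dividing by $\Om$ and using (\ref{eq:A5}), we obtain
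\begin{equation}\label{eq:A7}
(\p_t-\Delta)\psi=-\frac Q\Om-2B(\Ga,\Ga)+\psi\big(|A|^2-\Ric(\nu,\nu)\big)+O\big(\psi|\omega^\top|+|A|+1\big).
\end{equation}
Since $Q\ge0$ and $\psi\ge k_0$, this proves (1).\\

\emph{Step 3. A lower bound for $Q$.} Assume the hypothesis of (3). Then $d|A|\le2\ee$, and
\begin{equation}\label{eq:A8}
B=\psi\big(g+O(\ee)\big),\qquad\Om=2\psi^{-2}\big(1+O(\ee)\big),\qquad|\Ga|\le C\big(|\Na\log\psi|+\ee\big).
\end{equation}
Let $Z_{xx}$, $Z_{xy}$ and $Z_{yy}$ be the blocks of the Hessian of $Z$ in the bases $e_i$ and $e_i'$. Differentiating $Z$ and using (\ref{eq:A4}), we find
\begin{align*}
Z_{xx}&=B+F+O(d),\qquad Z_{xy}=-B+O(d),\\
F_{ij}&=\Om\big(\Na_i\Na_j\psi-\Ga_i\Na_j\psi-\Ga_j\Na_i\psi-\psi(BA)_{ij}+\Na_iA(e_j,\Ga)\big).
\end{align*}
Let $T=-4\theta\psi^{-1}S$, so that $|T|\le C\ee$, and let $P=(\mathrm{Id}-T)^{1/2}$. Evaluating the Hessian on the vectors $(Pe_i,e_i')$ gives
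$$\tr(P^2Z_{xx})+2\tr(PZ_{xy})+\tr Z_{yy}\ge0.$$
We subtract this from $Q=\tr Z_{xx}+2\tr Z_{xy}+\tr Z_{yy}$. Since $T-2(\mathrm{Id}-P)=-(\mathrm{Id}-P)^2$, we get
$$Q\ge\tr(TF)-\tr\big((\mathrm{Id}-P)^2B\big)-Cd|T|.$$

In dimension two we have $|S|^2=|A|^2$ and $\langle S,A\rangle=|A|^2-H^2$. By (\ref{eq:A8}) and the bound $|\Na A|\le\ee\psi^2$,
\begin{align*}
\Om^{-1}\tr(TF)&\ge\langle T,\Na^2\psi\rangle+4\theta\psi(|A|^2-H^2)-C\ee\psi\big(1+|A|^2+|\Na\log\psi|^2\big),\\
\Om^{-1}\tr\big((\mathrm{Id}-P)^2B\big)&\le(1+C\ee)\frac{\psi^3}8|T|^2=(1+C\ee)\,2\theta^2\psi|A|^2,\\
\Om^{-1}d|T|&\le C|A|\le C\ee\psi.
\end{align*}
Substituting these bounds in (\ref{eq:A7}) gives (3), and completes the proof of Proposition \ref{prop:two}.\qed

\end{document}
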